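\documentclass[11pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\hG}{\widehat{\Gamma}}

\begin{document}

\title{Purely pseudo-Anosov subgroups need not be stable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Durham and Taylor proved that a subgroup of a mapping class group is convex cocompact exactly when it is stable. Bestvina, Bromberg, Kent and Leininger then weakened stability to being undistorted and purely pseudo-Anosov. We show that the hypothesis on distortion cannot be removed, by constructing purely pseudo-Anosov closed surface subgroups that are at least exponentially distorted. This answers the Farb--Mosher question for finitely generated subgroups in the negative. It also gives surface bundles over surfaces whose fundamental groups contain no Baumslag--Solitar subgroups and are not hyperbolic.
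\end{abstract}

\section{Introduction}

A finitely generated subgroup $G$ of the mapping class group $\Mod(S)$ is \emph{convex cocompact} if it has a quasiconvex orbit in Teichm\"uller space \cite{FMo}. Durham and Taylor \cite{DT} showed that this property can be detected inside $\Mod(S)$. They call $G$ \emph{stable} if it is undistorted and any two quasigeodesics of $\Mod(S)$ with the same endpoints in $G$ lie within a Hausdorff distance that depends only on their constants. Their main theorem is that stability and convex cocompactness are equivalent.

Stability thus has two parts, one about distortion and one about fellow traveling. Bestvina, Bromberg, Kent and Leininger \cite{BBKL} proved that the second can be replaced by the requirement that $G$ is \emph{purely pseudo-Anosov}, meaning that each of its infinite order elements is pseudo-Anosov. The strongest form of the theorem that one could hope for would discard the first part as well.

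\begin{question}[Farb--Mosher]
Is every finitely generated, purely pseudo-Anosov subgroup of $\Mod(S)$ convex cocompact?
\end{question}

Farb and Mosher pose this for free groups as Question 1.5 of \cite{FMo}, and raise it for all finitely generated groups in the discussion that follows. The general form is Question 1.1 of \cite{BBKL}. The answer is positive for several classes of subgroups \cite{KLS,DKL,KMT,LR,CL}, and the question is listed as open in \cite{CCT}. We show that the answer is negative in general.

\begin{theorem}\label{main}
Let $S$ be the surface of genus two with four punctures, or a closed orientable surface of genus $5$ or of genus at least $8$. There is a subgroup $G\le \Mod(S)$, isomorphic to the fundamental group of a closed orientable surface of genus at least two, such that
\begin{enumerate}
\item every nontrivial element of $G$ is pseudo-Anosov, and
\item $G$ has infinite index in its normalizer and is at least exponentially distorted in $\Mod(S)$.
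\end{enumerate}
In particular, $G$ is neither stable nor convex cocompact.
\end{theorem}

So the characterizations in \cite{DT} and \cite{BBKL} become false without their hypothesis on distortion, even for surface groups. By a theorem of Behrstock \cite{Be}, every cyclic subgroup of $G$ is stable. Hence stability in $\Mod(S)$ cannot be tested one element at a time.

Gromov asked whether a group with a finite classifying space and no Baumslag--Solitar subgroups must be hyperbolic. Italiano, Martelli and Migliorini \cite{IMM} showed that it need not be. Kent and Leininger \cite{KL2} record as open whether a surface group extension can be a counterexample. Theorem \ref{main} settles this.

\begin{corollary}\label{bundles}
Let $S$ be closed, of genus $5$ or at least $8$. There is an $S$-bundle over a closed surface whose total space is a closed aspherical $4$-manifold, and whose fundamental group contains no Baumslag--Solitar subgroup (in particular, no $\Z^2$) and is not hyperbolic.
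\end{corollary}

The closest earlier work is the construction by Kent and Leininger \cite{KL2} of the first purely pseudo-Anosov surface subgroups, which they expect to be convex cocompact. We borrow its framework. A fixed-point-free homeomorphism $f$ of a surface $\Sigma$ gives a map $x\mapsto(x,fx)$ to a configuration space. As reported in \cite{KL2}, Wright observed that the resulting surface group is purely pseudo-Anosov if $\Sigma$ is closed and every curve is distinct from and fills with its image. Thurston had proposed using more points. Kent and Leininger extended such representations to the mapping torus of $f$. They and Wright noted that a pseudo-Anosov example on a closed surface would give a subgroup that is not convex cocompact. The difficulty is that filling tends to force fixed points \cite{AFT}. The example in \cite{KL2} lives on a punctured torus, and its fiber group contains reducible elements.

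We get around this difficulty in two ways. First, we allow fixed points of index zero, which an orientation-reversing pseudo-Anosov map has at its odd-pronged singularities (see \cite{JG}). In genus two we find such a map $f$ with no other fixed points. Combining it with a fixed-point-free symmetry $r$ of order six, as in the constructions of Atiyah and Kodaira, we use the four points $x,rx,fx,rfx$. This embeds the fundamental group of a \emph{closed} fibered hyperbolic $3$-manifold in a mapping class group. Second, we do not insist that the original fiber be purely pseudo-Anosov. We show that the reducible elements are scarce, and then use Agol's theorem to find another fiber, in a finite cover, that misses all of them.

Our groups are not free, and Question 1.5 of \cite{FMo} in its original form for free groups remains open. We also do not decide Wright's question about two points, or whether convex cocompact surface subgroups exist.

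\section{Background}

We refer to \cite{FM} for standard material on mapping class groups. Punctures are treated as marked points when convenient.

\subsection{Stability and distortion}
A finitely generated subgroup $G\le\Mod(S)$ is \emph{at least exponentially distorted} if it contains elements $g_n$ whose word length is $O(n)$ in $\Mod(S)$ and grows exponentially in $G$. Such a subgroup fails each condition in the next theorem.

\begin{theorem}[\cite{DT,BBKL}]\label{known}
Let $S$ have genus $g$ and $p$ punctures, with $3g-3+p\ge 2$. For a finitely generated subgroup of $\Mod(S)$, it is equivalent to be convex cocompact, to be stable, and to be undistorted and purely pseudo-Anosov.
\end{theorem}

\subsection{Curves in genus two}\label{genustwo}
Let $\Sigma$ be a closed orientable surface of genus two. A \emph{curve} is a free homotopy class of essential unoriented loops, not necessarily simple. We realize curves as geodesics in a hyperbolic metric, so that $i(\gamma,\delta)=0$ exactly when the geodesics do not cross transversely. Put $V=H_1(\Sigma;\Z/2)$. A simple curve separates if and only if its class in $V$ is zero.

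Let $\iota$ be an orientation-preserving involution of $\Sigma$ with six fixed points, the \emph{Weierstrass points}. We use the following standard facts; see \cite{HS,FM}.
\begin{enumerate}
\item[(a)] The involution $\iota$ preserves every simple curve, and each side of a separating curve. In an $\iota$-invariant metric, it acts on a nonseparating simple closed geodesic as a reflection.
\item[(b)] The fifteen nonzero elements of $V$ correspond to the unordered pairs of Weierstrass points. The correspondence is equivariant for homeomorphisms commuting with $\iota$.
\item[(c)] A separating simple curve cuts $\Sigma$ into two one-holed tori. Distinct separating simple curves intersect.
\item[(d)] In a one-holed torus, two distinct nonperipheral simple curves fill. The complement of an essential arc is an annulus, and the annuli complementary to two disjoint essential arcs have cores that intersect at most once.
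\end{enumerate}

The next lemma is a version of Kra's criterion for point-pushing maps \cite{Kra}; compare \cite{IIY}.

\begin{lemma}\label{push}
Let $b_t\colon S^1\to\Sigma$, $t\in S^1$, be a continuous family of essential loops, and let $y\colon S^1\to\Sigma$ be an essential loop. If $y(t)$ is not in the image of $b_t$ for any $t$, then $i(b_0,y)=0$.
\end{lemma}

\begin{proof}
Otherwise there are crossing lines $\ell,\ell'\subset\mathbb H^2$ covering the geodesics of $b_0$ and $y$. Lift the family to maps $\tilde b_t\colon\R\to\mathbb H^2$, $t\in\R$, with $\tilde b_0$ at bounded distance from $\ell$. Lift $y$ to a path $\tilde y$ at bounded distance from $\ell'$. The family is a map of a torus, and the image of the fundamental group of this torus is abelian, so it consists of translations along $\ell$. Hence all the $\tilde b_t$ join the two ends of $\ell$ inside one bounded neighborhood of $\ell$.

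Fix an end of $\ell'$ and consider the mod $2$ intersection number of $\tilde b_t$ with the ray from $\tilde y(t)$ to that end. This number is constant in $t$, because $\tilde b_t$ never meets $\tilde y(t)$. But it is $0$ when $\tilde y(t)$ is near the chosen end and $1$ when $\tilde y(t)$ is near the other.
\end{proof}

\subsection{Fibered $3$-manifolds}
By Thurston's theorem, the mapping torus of an orientation-preserving homeomorphism of a closed surface of genus at least two is hyperbolic if and only if the mapping class is pseudo-Anosov \cite{Ot}. We need two further results.

\begin{theorem}[\cite{Ti,Th}]\label{open}
Let $M$ be a closed $3$-manifold and let $\chi,\omega\in H^1(M;\Z)$. If $\chi$ is induced by a fibration over the circle, then so is $N\chi+\omega$ for all sufficiently large integers $N$.
\end{theorem}

\begin{theorem}[Agol \cite{Ag1,Ag2}]\label{agol}
Let $\Gamma$ be the fundamental group of a closed hyperbolic $3$-manifold. There are finite index subgroups $\Gamma_0\ge\Gamma_1\ge\cdots$ with trivial intersection such that $\Gamma_{i+1}$ contains the kernel of $\Gamma_i\to H_1(\Gamma_i;\Q)$ for each $i$.
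\end{theorem}

It follows that every nontrivial $g\in\Gamma$ has a power that is nonzero in the rational homology of some finite index subgroup. Indeed, take a nontrivial power of $g$ in $\Gamma_0$, and the last $\Gamma_i$ that contains it.

\section{Two homeomorphisms in genus two}

In this section we build the maps $r$ and $f$ and study their action on $V$.

Let $P$ be the quotient of $\R^2$ by the maps $x\mapsto\pm x+z$, $z\in\Z^2$. It is a flat sphere with four corners of angle $\pi$,
\[
a=[0,0],\qquad b=[0,\tfrac12],\qquad u=[\tfrac12,0],\qquad v=[\tfrac12,\tfrac12].
\]
The matrix
\[
A=\begin{pmatrix}1&2\\1&1\end{pmatrix}
\]
has eigenvalues $1\pm\sqrt2$ and induces an orientation-reversing homeomorphism $\bar f$ of $P$. It fixes $a$ and $b$ and exchanges $u$ and $v$. We have
\[
(A-I)x=(2x_2,\;x_1),\qquad (A+I)x=(2x_1+2x_2,\;x_1+2x_2).
\]
Each of these vectors is integral exactly when $x_1\in\Z$ and $2x_2\in\Z$. So \emph{$a$ and $b$ are the only fixed points of $\bar f$}.

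Define $\theta\colon H_1(P\setminus\{a,b,u,v\})\to\Z/6$ by sending the positively oriented loops around $a,b,u,v$ to $2,-2,3,3$. Let $\Sigma\to P$ be the associated cyclic branched cover, and let $r$ be the deck transformation corresponding to $1\in\Z/6$. There are two points over each of $a,b$ and three points over each of $u,v$. So $\Sigma$ has Euler characteristic $-12+10=-2$ and genus two.

Let $Z$ be the set of four points over $a$ and $b$. The lifted flat metric has cone angle $3\pi$ at each point of $Z$ and no other singularities. Points of $Z$ have stabilizer $\langle r^2\rangle$, and points over $u$ and $v$ have stabilizer $\langle r^3\rangle$. Therefore $r$ has no fixed points, and $\iota=r^3$ is an involution whose six fixed points are those over $u$ and $v$. We fix an $r$-invariant hyperbolic metric in which to realize curves.

Since $\bar f$ reverses orientation, $\theta\circ\bar f_*=-\theta$. So $\bar f$ lifts to a homeomorphism $f$ of $\Sigma$, and $frf^{-1}=r^{-1}$. Set $\phi=f^2$. This map commutes with $r$ and $f$. It is affine with derivative $\pm A^2$, and so it is an orientation-preserving pseudo-Anosov map. Every lift $\psi=r^jf^{\pm1}$ of $\bar f^{\pm1}$ satisfies
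\begin{equation}\label{psi}
\psi r\psi^{-1}=r^{-1}\qquad\text{and}\qquad\psi^2=\phi^{\pm1}.
\end{equation}
In particular, $\psi$ preserves no curve. All fixed points of $\psi$ lie in $Z$.

\begin{lemma}\label{basis}
Let $\psi$ be a lift of $\bar f^{\pm1}$ and let $x\in V$ be nonzero. Then $x+rx+r^2x=0$, and $x,\ rx,\ \psi x,\ r\psi x$ is a basis of $V$.
\end{lemma}

\begin{proof}
The map $r$ acts on the Weierstrass points as a product of two disjoint $3$-cycles. We claim that $\phi$ does too.

Let $e\subset P$ be the image of the segment from $(\frac12,0)$ to $(\frac12,\frac12)$. Then $\bar f(e)$ is the image of the segment from $(\frac12,\frac12)$ to $(\frac32,1)$. The lines $\Z\times\R$ form the full preimage of an arc from $a$ to $b$, and the loop $e\cdot\bar f(e)$ crosses this arc exactly once. So this loop generates the fundamental group of the annulus $P\setminus\{a,b\}$. Over this annulus, $\Sigma/\iota\to P$ is the connected unbranched cover of degree three. Hence no lift of the loop to $\Sigma$ is closed.

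Lift $e$ to an arc $\tilde e$ from $\tilde u$ to $\tilde v$, and choose a lift $f'$ of $\bar f$ with $f'\tilde u=\tilde v$. The path $\tilde e\cdot f'(\tilde e)$ lifts our loop and ends at $f'\tilde v=\phi\tilde u$. So $\phi\tilde u\ne\tilde u$. As $\phi$ commutes with $r$, it is a $3$-cycle on the points over $u$. As it commutes with $f$, it is also a $3$-cycle on the points over $v$. This proves the claim.

A product of two disjoint $3$-cycles preserves no pair. By (b), neither $r$ nor $\phi$ fixes a nonzero vector of $V$. Since $r^3=1$ on $V$, we get $1+r+r^2=0$. Thus $W=\{0,x,rx,r^2x\}$ is a two-dimensional subspace whose nonzero vectors are cyclically permuted by $r$. The subspace $\psi W$ is $r$-invariant and is spanned by $\psi x$ and $r\psi x$. If $W\cap\psi W\ne0$, then $\psi W=W$. In that case \eqref{psi} shows that $\psi$ acts on the nonzero vectors of $W$ as a transposition, so $\phi$ fixes them. This is a contradiction, and so $V=W\oplus\psi W$.
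\end{proof}

\section{Most curves fill with their images}

Call a curve $\gamma$ on $\Sigma$ \emph{exceptional} if there is a simple curve $c$ with
\[
i(c,\gamma)=i(c,r\gamma)=i(c,f\gamma)=i(c,rf\gamma)=0.
\]
The goal of this section is the following finiteness statement.

\begin{proposition}\label{finite}
There are finitely many $\phi$-orbits of simple curves such that every exceptional curve is a power of a curve in one of these orbits.
\end{proposition}

We first treat the configuration to which the general case reduces.

\begin{lemma}\label{tori}
Let $\psi$ be a lift of $\bar f^{\pm1}$. Up to the action of $\phi$, there are only finitely many pairs of simple curves $(\delta,s)$ such that $\delta$ is nonseparating, $s$ is separating, and $s$ is disjoint from $\delta,\ r\delta,\ \psi\delta,\ r\psi\delta$.
\end{lemma}

\begin{proof}
Let $Y$ and $Y'$ be the two sides of $s$, with $\delta\subset Y$. By Lemma \ref{basis}, each side contains exactly two of the four curves, and these two fill it. So $s$ is determined by $\delta$, and it suffices to show that $\delta$ lies in finitely many orbits.

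Suppose that $r\delta\subset Y$. The map $\psi r^{-1}$ takes $\{\delta,r\delta\}$ to $\{r\psi\delta,\psi\delta\}$. It therefore takes $Y$ to $Y'$ and preserves $s$, contrary to \eqref{psi}. Hence $r\delta\subset Y'$. Since $r^3\delta=\delta$, the curves $\delta,r\delta,r^2\delta$ are pairwise disjoint and distinct. Call their union $\Delta$.

Let $\epsilon$ be whichever of $\psi\delta,r\psi\delta$ lies in $Y$, so that $\psi\Delta=\epsilon\cup r\epsilon\cup r^2\epsilon$. The other one is $r\epsilon$ or $r^{-1}\epsilon$, and it lies in $Y'$. If it were $r\epsilon$, then $r$ would take $Y$ to $Y'$. Then $r^3=\iota$ would exchange the sides of $s$, contrary to (a). We conclude that
\[
\delta,\ \epsilon\subset Y\qquad\text{and}\qquad r\delta,\ r^{-1}\epsilon\subset Y'.
\]
In particular $i(\delta,r^{-1}\epsilon)=0$, and applying $r^2$ gives $i(r^2\delta,r\epsilon)=0$.

In $V$ we have $r^2\delta=\delta+r\delta$ and $r\epsilon=\epsilon+r^{-1}\epsilon$. Neither class is carried by one side of $s$, so both $r^2\delta$ and $r\epsilon$ cross $s$. Inside $Y$, the curve $r^2\delta$ contains an essential arc missing $\delta$, and $r\epsilon$ contains an essential arc missing $\epsilon$. These arcs are disjoint, so $i(\delta,\epsilon)\le1$ by (d). The same argument in $Y'$ gives $i(r\delta,r^{-1}\epsilon)\le1$, that is, $i(\delta,r\epsilon)\le1$. Thus $i(\delta,\psi\Delta)\le2$, and by symmetry
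\begin{equation}\label{six}
i(\Delta,\psi\Delta)\le6.
\end{equation}

We now descend to $P$. The geodesics $\delta,r\delta,r^2\delta$ are disjoint and $\iota$ acts on each as a reflection. So $\Delta$ is the full preimage of an embedded arc from $u$ to $v$ that misses $a$ and $b$. Relative to the corners, this arc is isotopic to a straight segment, with some primitive direction $w=(w_1,w_2)\in\Z^2$. Then $\psi\Delta$ is isotopic to the preimage of the segment from $u$ to $v$ with direction $A^{\pm1}w$. The preimages of the two segments are transverse flat geodesics missing $Z$. The flat metric on $\Sigma$ is nonpositively curved, so they are in minimal position.

On the torus $\R^2/\Z^2$, which doubly covers $P$, the two segments lift to closed geodesics meeting in
\[
|\det(w,A^{\pm1}w)|=|w_1^2-2w_2^2|
\]
points. So the segments meet in at least half this many points, and \eqref{six} gives $|w_1^2-2w_2^2|\le12$. Identify $w$ with $w_1+w_2\sqrt2$, so that $A$ becomes multiplication by $1+\sqrt2$. The elements of $\Z[\sqrt2]$ of bounded norm form finitely many orbits under multiplication by $(1+\sqrt2)^2$. Since $w$ determines $\Delta$, there are finitely many possibilities for $\Delta$, and hence for $\delta$, up to the action of $\phi$.
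\end{proof}

\begin{proof}[Proof of Proposition \ref{finite}]
Let $\gamma$ be exceptional, with $c$ as in the definition. Then $\gamma$ has zero intersection number with each of
\begin{equation}\label{four}
c,\qquad r^{-1}c,\qquad f^{-1}c,\qquad f^{-1}r^{-1}c=rf^{-1}c.
\end{equation}

Suppose first that $c$ separates. The separating curves $c$ and $f^{-1}c$ are distinct, so they intersect. Hence $\gamma$ lies on one side of $c$ and misses an essential arc there. By (d), $\gamma$ is a power of a nonseparating simple curve $\delta$. The pair $(\delta,c)$ is as in Lemma \ref{tori}, with $\psi=f$.

Now suppose that $c$ is nonseparating. Put $\delta=r^{-1}c$ and $\psi=f^{-1}r$. The curves in \eqref{four} are then $r\delta,\ \delta,\ \psi\delta,\ r\psi\delta$, and they form a basis of $V$ by Lemma \ref{basis}. Each of them crosses another, because the intersection form on $V$ is nondegenerate. So $\gamma$ is not a power of any of them, and it lies in a component $U$ of the complement of their union. This component is $\pi_1$-injective. Every simple closed curve in $U$ misses a basis of $V$, and hence separates $\Sigma$. If $U$ had negative Euler characteristic, it would contain two disjoint distinct separating curves, contrary to (c). So $U$ is an annulus, and $\gamma$ is a power of its separating core $s$. The pair $(\delta,s)$ is as in Lemma \ref{tori}.
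\end{proof}

\section{A closed $3$-manifold group in the mapping class group}

Let $\hG$ be the group of all lifts to the universal cover $\widetilde\Sigma$ of the homeomorphisms $r^jf^k$. Define $\chi\colon\hG\to\Z$ by sending each lift of $r^jf^k$ to $k$. Let $\Gamma\le\hG$ consist of the lifts of powers of $\phi$. This subgroup has finite index and is the fundamental group of the mapping torus of $\phi$, a closed hyperbolic $3$-manifold. Its fiber subgroup is $\pi_1\Sigma=\Gamma\cap\ker\chi$. In particular, $\Gamma$ is torsion-free, and any two commuting elements of infinite order in $\hG$ have a common nontrivial power.

In this section we construct a representation of $\Gamma$ and constrain its reducible elements.

\subsection{The representation}
Write $(f_1,f_2,f_3,f_4)=(1,r,f,rf)$, and let $\Conf_4(\Sigma)$ be the space of ordered quadruples of distinct points. Since $r$ has no fixed points and lifts of $\bar f$ have none outside $Z$, we obtain a map
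\[
F\colon\Sigma\setminus Z\to\Conf_4(\Sigma),\qquad F(x)=(f_1x,\ f_2x,\ f_3x,\ f_4x).
\]
It commutes with $\phi$. The points do collide as $x$ approaches $Z$, but the next lemma shows that they do not braid there.

\begin{lemma}\label{index}
The image under $F$ of a small loop around a point $z\in Z$ is null-homotopic in $\Conf_4(\Sigma)$.
\end{lemma}

\begin{proof}
We have $\{fz,rfz\}=\{z,rz\}$. So for $x$ near $z$, two of the four points lie in a small disk about $z$, and the other two lie in a disjoint disk about $rz$. The first pair is $(x,\psi x)$ and the second is the image under $r$ of $(x,\psi'x)$, where $\psi$ and $\psi'$ are lifts of $\bar f$ fixing $z$. A pure braid on two strands in a disk is determined by its winding number. It is therefore enough to show that, for each lift $\psi$ fixing $z$, the vector $x-\psi x$ has winding number zero as $x$ circles $z$.

The lifts fixing $z$ are $\psi$, $r^2\psi$ and $r^4\psi$. By \eqref{psi} they are conjugate under $\langle r^2\rangle$, so they all have the same winding number $n$. Let $\zeta$ be the complex coordinate on $\R^2$ centered at a point above the corner that $z$ covers. Then $\Sigma$ has a local coordinate $x$ at $z$ with $x^3=\zeta^2$, in which $r^2$ is multiplication by a primitive cube root of unity. Thus
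\[
(x-\psi x)(x-r^2\psi x)(x-r^4\psi x)=x^3-(\psi x)^3=\zeta^2-(A\zeta)^2=(\zeta-A\zeta)(\zeta+A\zeta).
\]
Let $\zeta$ go three times around the origin, so that $x$ goes around twice. The left side has winding number $6n$. Since $\det(I-A)=-2$ and $\det(I+A)=2$, the right side has winding number $-3+3=0$. Hence $n=0$.
\end{proof}

Consequently, for a path $\eta$ in $\Sigma\setminus Z$, the homotopy class of $F\circ\eta$ relative to its endpoints depends only on the homotopy class of $\eta$ in the closed surface $\Sigma$.

Fix $x_0\in\Sigma\setminus Z$ and a lift $\tilde x_0$. Let $\dot\Sigma$ be $\Sigma$ with the four marked points $f_ix_0$. Given $g\in\Gamma$ covering $\phi^k$, choose a path $\tilde\eta$ from $g\tilde x_0$ to $\tilde x_0$ whose projection $\eta$ misses $Z$. Choose an isotopy $H_t$ of $\Sigma$ with
\[
H_0=\mathrm{id},\qquad H_t(f_i\eta(0))=f_i\eta(t)\quad\text{for }i=1,\dots,4.
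\]
Since $f_i\eta(0)=\phi^kf_ix_0$, the map $H_1\phi^k$ fixes each marked point. Set
\[
\rho(g)=[H_1\phi^k]\in\Mod(\dot\Sigma).
\]
By Lemma \ref{index}, this does not depend on the choices.

If $g'$ has data $\tilde\eta',H'_t,k'$, then for $gg'$ we may use the path $g\tilde\eta'$ followed by $\tilde\eta$. The corresponding isotopy is $\phi^kH_t'\phi^{-k}$ followed by $H_t$. So $\rho(gg')=[H_1\phi^kH_1'\phi^{k'}]=\rho(g)\rho(g')$, and $\rho$ is a homomorphism. It is injective, since forgetting all the marked points but $x_0$ gives the usual embedding of $\Gamma$ coming from the Birman exact sequence.

\subsection{Reducible elements}

\begin{proposition}\label{reducible}
Let $g\in\Gamma$ be nontrivial, and suppose that $\rho(g)$ is not pseudo-Anosov. Then one of the following holds.
\begin{enumerate}
\item The element $g$ lies in $\pi_1\Sigma$ and represents an exceptional curve.
\item There are $h\in\hG$ with $\chi(h)=1$ and nonzero integers $m,n$ with $g^m=h^n$.
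\end{enumerate}
\end{proposition}

\begin{proof}
Both conclusions are unaffected by replacing $g$ with a nonzero power. So we may assume that $\rho(g)$ preserves an oriented essential simple closed curve $c$ in $\dot\Sigma$. For any choice of $\eta$, we can then choose $H_t$ so that $H_1\phi^k$ fixes $c$ pointwise.

\smallskip
\noindent\emph{Case 1: $c$ is essential in $\Sigma$.} Then $\phi^k$ preserves a curve, so $k=0$ and $\eta$ is a loop representing the curve $\gamma$ determined by $g$. The loops $H_t\circ c$ form a closed family, and $H_t\circ c$ misses $f_i\eta(t)$. Lemma \ref{push} gives $i(c,f_i\gamma)=0$ for each $i$. This is (1).

\smallskip
In the remaining cases, $c$ bounds a disk $D\subset\Sigma$ containing at least two marked points, and $H_1\phi^k$ preserves $D$. Let $f_ix_0$ and $f_jx_0$ be distinct marked points in $D$. Choose lifts $\tilde f_i,\tilde f_j\in\hG$ such that $\tilde f_i\tilde x_0$ and $\tilde f_j\tilde x_0$ lie in the same lift $\widetilde D$ of $D$, and put
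\[
h=\tilde f_i^{-1}\tilde f_j.
\]
Lift $H_t$ to $\widetilde H_t$, starting at the identity. Then $\widetilde H_1\tilde f_ig\tilde f_i^{-1}$ is a lift of $H_1\phi^k$ that fixes $\tilde f_i\tilde x_0$, and so it preserves $\widetilde D$. The same is true with $j$ in place of $i$. Only one lift of $H_1\phi^k$ preserves $\widetilde D$, so $\tilde f_ig\tilde f_i^{-1}=\tilde f_jg\tilde f_j^{-1}$. That is, $g$ commutes with $h$.

Either $\chi(h)=\pm1$, or $h$ covers one of the fixed-point-free isometries $r^{\pm1}$. In both cases $h$ has infinite order. Therefore $g$ and $h$ have a common nontrivial power.

\smallskip
\noindent\emph{Case 2: we can take $i\in\{1,2\}$ and $j\in\{3,4\}$.} Then $\chi(h)=1$, and (2) holds.

\smallskip
\noindent\emph{Case 3: $D$ contains exactly two marked points, and $(i,j)$ is $(1,2)$ or $(3,4)$.} Here $f_j=rf_i$ and $h$ covers $r^{\pm1}$. After passing to a power, $g=h^{-6m}$ with $m\ge1$. Choose a path $\tilde\eta\colon\R\to\widetilde\Sigma$ with $\tilde\eta(0)=\tilde x_0$ and $\tilde\eta(t+1)=h\tilde\eta(t)$, whose projection $\eta$ misses $Z$. Then $\eta$ has period $6$, and we can compute $\rho(g)$ from the loop $\eta|_{[0,6m]}$. Let $H_t$, $0\le t\le6m$, be a corresponding isotopy with $H_{6m}(D)=D$.

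Let $x(t)=f_i\eta(t)$, and let $y(t)$ be the other of the two points $\eta(t)$ and $f\eta(t)$. The four moving points are $x(t),\ rx(t),\ y(t),\ ry(t)$. Since $\tilde f_i\tilde\eta(t+1)=\tilde f_j\tilde\eta(t)$ and $y=f^{\pm1}x$, we have
\begin{equation}\label{rotate}
x(t+1)=rx(t),\qquad y(t+1)=r^{-1}y(t).
\end{equation}
Choose a continuous family of paths $\beta_t$ in $D$ from $x(0)$ to $rx(0)$ with $\beta_{6m}=H_{6m}^{-1}\circ\beta_0$, and put $\alpha_t=H_t\circ\beta_t$. Then $\alpha_{6m}=\alpha_0$, and we extend the family periodically to all $t\in\R$. The path $\alpha_t$ misses $y(t)$ and $ry(t)$. It has a lift joining $\tilde f_i\tilde\eta(t)$ to $\tilde f_j\tilde\eta(t)$, so it is homotopic in $\Sigma$, relative to its endpoints, to $x|_{[t,t+1]}$.

We now use the fact that the two rotations in \eqref{rotate} go in opposite directions. For $q\in\Z$, the path $r^q\alpha_{t-q}$ is again homotopic to $x|_{[t,t+1]}$. It misses $r^qy(t-q)=r^{2q}y(t)$, and it also misses $r^{2q+1}y(t)$. Hence for \emph{every} integer $l$ there is a $6m$-periodic family of paths $\alpha_{l,t}$, homotopic to $x|_{[t,t+1]}$, that misses $r^ly(t)$. The concatenation
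\[
b_t=\alpha_{0,t}\cdot r\alpha_{-1,t}\cdot r^2\alpha_{-2,t}\cdots r^5\alpha_{-5,t}
\]
is a $6m$-periodic family of loops. The loop $b_t$ is homotopic to $x|_{[t,t+6]}$ and misses $y(t)$. Let $\gamma$ be the curve $\eta|_{[0,6]}$, which represents $h^6\ne1$. Lemma \ref{push} gives $i(\gamma,f\gamma)=0$.

The geodesics $\gamma$ and $f\gamma$ are distinct, since $f$ preserves no curve. They are therefore disjoint, and some boundary component of a regular neighborhood of $\gamma$ is essential and misses both. By \eqref{rotate}, $r\gamma=\gamma$ and $rf\gamma=f\gamma$. So $\gamma$ is exceptional, and (1) holds.
\end{proof}

\section{Purely pseudo-Anosov does not imply stable}

It remains to find a fiber that avoids both kinds of elements in Proposition \ref{reducible}. The first kind is handled by homology in a finite cover, and the second by a congruence.

\begin{theorem}\label{refiber}
There are a finite index subgroup $\Gamma'\le\Gamma$ and a homomorphism $\xi\colon\Gamma'\to\Z$, induced by a fibration over the circle, such that $\rho(g)$ is pseudo-Anosov for every nontrivial $g\in\ker\xi$.
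\end{theorem}

\begin{proof}
By Proposition \ref{finite}, there are nontrivial $g_1,\dots,g_k\in\pi_1\Sigma$ such that each element representing an exceptional curve is conjugate in $\Gamma$ to a power of some $g_j$. By Theorem \ref{agol}, a power of each $g_j$ is nonzero in the rational homology of some finite index subgroup of $\Gamma$. Let $\Gamma'\le\Gamma$ be a finite index normal subgroup of $\hG$ contained in all of these subgroups, and put $d=[\hG:\Gamma']$.

Each $g_j^d$ is nonzero in $H_1(\Gamma';\Q)$. By normality, so is each of its conjugates in $\hG$, and these conjugates represent only finitely many homology classes. Choose a homomorphism $\omega\colon\Gamma'\to\Z$ that is nonzero on all of them. The restriction of $\chi$ to $\Gamma'$ is induced by a fibration. By Theorem \ref{open}, so is
\[
\xi=N\chi+(d+1)\omega
\]
for all large $N$. We take $N\equiv1\pmod{d+1}$.

Let $g\in\Gamma'$ be nontrivial with $\rho(g)$ not pseudo-Anosov. We check that $\xi(g)\neq0$. In case (1) of Proposition \ref{reducible}, $\chi(g)=0$, and $g^d$ is a nonzero power of a conjugate of some $g_j^d$. So $\xi(g^d)=(d+1)\omega(g^d)\ne0$. In case (2), we have $h^d\in\Gamma'$ and
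\[
\xi(h^d)\equiv\chi(h^d)=d\not\equiv0\pmod{d+1}.
\]
Since $g^{md}=(h^d)^n$ with $n\ne0$, we again get $\xi(g)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
First let $S=\dot\Sigma$. With $\Gamma'$ and $\xi$ as in Theorem \ref{refiber}, put $K=\ker\xi$ and $G=\rho(K)$. Then $K$ is the fundamental group of a fiber of a closed orientable hyperbolic $3$-manifold, so it is a closed orientable surface group of genus at least two. Every nontrivial element of $G$ is pseudo-Anosov.

Let $t\in\Gamma'$ generate $\Gamma'/K$. Conjugation by $t$ acts on $K$ by the monodromy of the fibration, which is pseudo-Anosov. No nonzero power of this automorphism is inner, so $G$ has infinite index in its normalizer. For nontrivial $g\in K$, the word length of $t^ngt^{-n}$ in $K$ grows exponentially in $n$ \cite[Chapter 14]{FM}. The word length of $\rho(t)^n\rho(g)\rho(t)^{-n}$ in $\Mod(S)$ is $O(n)$. So $G$ is at least exponentially distorted, and by Theorem \ref{known} it is neither stable nor convex cocompact.

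For closed surfaces we use branched covers, as in \cite{KL2}. Let $S\to\Sigma$ be a connected finite cover, branched over the four marked points, with local degree at least two at every point above them. The elements $g\in\Gamma'$ for which $\rho(g)$ lifts to $S$ form a finite index subgroup. Their lifts, up to lifted isotopies, form an extension $L$ of this subgroup by the finite deck group. There is a natural homomorphism $L\to\Mod(S)$, and it is injective on the deck group. The preimage of a torsion-free finite index subgroup of $\Mod(S)$ therefore projects isomorphically onto a finite index subgroup $\Gamma''\le\Gamma'$. This gives a homomorphism $\rho'\colon\Gamma''\to\Mod(S)$ lifting $\rho$.

The invariant foliations of a pseudo-Anosov map of $\dot\Sigma$ have at least one prong at each marked point. Their lifts have at least two prongs at every point of $S$. So $\rho'$ sends each nontrivial element of $K\cap\Gamma''$ to a pseudo-Anosov class. This subgroup is again a fiber subgroup, and the previous paragraphs apply to $G=\rho'(K\cap\Gamma'')$.

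Finally we compute the genus. Over a closed orientable surface of positive genus, any branch data with even total branching is realized by a connected cover \cite{EKS}. A cover of degree $n$ with $k$ points above the four marked points has total branching $4n-k$ and genus $3n+1-k/2$. For $n=2$ and $n=3$ we take $k=4$, which gives genus $5$ and $8$. For $n\ge4$ we can take $k=4$, $6$ or $8$ with all local degrees at least two. This gives genus $3n-1$, $3n-2$ and $3n-3$, and hence every genus at least $9$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bundles}]
The subgroup $G\le\Mod(S)$ of Theorem \ref{main} is the monodromy group of an $S$-bundle over a closed surface of genus at least two. The total space is closed and aspherical, and its fundamental group is an extension
\[
1\to\pi_1S\to E_G\to G\to1.
\]
Because $G$ is torsion-free and purely pseudo-Anosov, $E_G$ has no Baumslag--Solitar subgroups \cite{KL1}. If $E_G$ were hyperbolic, then $G$ would be convex cocompact by \cite[Theorem 1.2]{FMo}, and it is not.
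\end{proof}

\end{document}
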